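# On the Enumeration of Arithmetic Surfaces

Claude

*Autonomous unpublished manuscript*

## 1. Introduction.

Belolipetsky, Gelander, Lubotzky and Shalev [2] study the number $AS(g)$ of compact Riemann surfaces of genus $g$ uniformized by an arithmetic Fuchsian group. They prove that
$$\log AS(g)\sim 2g\log g. \tag{1}$$
This leaves $AS(g)$ undetermined up to a factor $g^{o(g)}$, and it does not say what most arithmetic surfaces look like.

A basic invariant is the least positive Laplace eigenvalue $\operatorname{gap}(X)$. Selberg's conjecture predicts $\operatorname{gap}(X)\ge 1/4$ for congruence surfaces, whereas cyclic covers give arithmetic surfaces with arbitrarily small gap. Louder and Magee [12] constructed closed arithmetic surfaces whose gaps tend to $1/4$. Magee, Puder and van Handel [16] proved the same for almost all covers of a fixed closed orientable surface of gap at least $1/4$. Such covers, however, form a vanishing proportion of all arithmetic surfaces.

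We determine both the number and the typical gap. We show that
$$AS(g)\sim\frac{1}{2\pi\sqrt{42}\,g}\left(\frac{84(g-1)}{e}\right)^{2g-2}. \tag{2}$$
If $A(h)$ counts the isometry classes of closed arithmetic hyperbolic surfaces of Euler characteristic $-h$, orientable or not, then
$$A(h)\sim\frac{1}{2\sqrt{\pi h}}\left(\frac{84h}{e}\right)^{h}. \tag{3}$$
In both families *almost every surface has gap $1/4+o(1)$*.

The method resembles Stanley's count [19] of the large tableaux containing a fixed small one. He expands the count exactly in characters, with the small tableau entering through restriction to a smaller symmetric group, and reads the result as an asymptotic expansion. In Section 2 we give a similar expansion for surfaces glued from $n$ triangles and containing a fixed pattern. Reflections force us to use zonal spherical functions, for which we prove an analogue of the Fomin–Lulov bound. Section 3 finds the leading term, Section 4 deduces the spectral gap, and Section 5 shows that one triangle accounts for almost all arithmetic surfaces.

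## 2. A formula for $N(n;K)$.

Fix integers $m_1,m_2,m_3\ge2$ with $\mu=1-\sum 1/m_i>0$, and read subscripts modulo 3. Let $T$ be the triangle in the hyperbolic plane $\mathbb H$ whose sides $i$ and $i+1$ meet at *corner* $i$ in the angle $\pi/m_i$. Let $W$ be the group generated by the reflections in its sides, and $W^+$ the orientation-preserving subgroup. The letter $C$ denotes constants that may change from line to line.

Let $\Omega$ be a set of $n=2k$ copies of $T$, called *tiles*. We treat two cases together.

* Case $\theta=2$. A *matching* is any perfect matching of $\Omega$. Put $G=\mathfrak S_{2k}$ and $\Delta=W$.
* Case $\theta=1$. Half the tiles are black and half are white, and a matching must join opposite colors. Put $G=\mathfrak S_k\times\mathfrak S_k$ and $\Delta=W^+$.

There are $M_k=\prod_{j=0}^{k-1}(1+\theta j)$ matchings. A pair of matchings has *type* $\rho\vdash k$ if its union consists of cycles of lengths $2\rho_1,2\rho_2,\dots$. Each matching has $\theta^{k-\ell(\rho)}k!/z_\rho$ partners of type $\rho$, in the notation of [14]. Call this number $v_m(k)$ when $\rho=(m^{k/m})$.

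A *gluing* is a triple of matchings $(s_1,s_2,s_3)$ in which each $(s_i,s_{i+1})$ has type $(m_i^{k/m_i})$. Joining the sides $i$ according to $s_i$ gives a closed hyperbolic surface $X$, possibly disconnected, of Euler characteristic $-\mu k$. It is oriented if $\theta=1$. A gluing also defines an action of $W$ on $\Omega$ whose stabilizers are torsion-free subgroups of $\Delta$. We always assume that each $m_i$ divides $k$, and that $\mu k$ is even if $\theta=1$.

A *pattern* $K$ is a finite set of tiles with three partial matchings, such that each component of the graph of $i$-edges and $(i+1)$-edges is a $2m_i$-cycle or a path with at most $2m_i$ tiles. If $\theta=1$, it comes with a proper coloring. The paths are called *fans*.

If $K$ has $V$ tiles, $b_i$ edges labelled $i$, and $a_i$ cycles at corner $i$, then it glues to a surface of Euler characteristic
$$\chi(K)=V-\sum b_i+\sum a_i.$$
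The fans correspond to the boundary vertices of this surface. Place $K$ in $\Omega$, and let $N(n;K)$ be the number of gluings containing it.

We use the following facts from [14, VII.1–2]. The permutation module on matchings is multiplicity-free and equals $\bigoplus_{\lambda\vdash k}U_\lambda$. Here $U_\lambda$ has character $\chi^{2\lambda}$ if $\theta=2$, and $\chi^\lambda\times\chi^\lambda$ if $\theta=1$. Put $F_\lambda=\dim U_\lambda$. The projection onto $U_\lambda$ has matrix
$$E_\lambda(s,s')=F_\lambda\,\omega^\lambda(s,s')/M_k .$$
The spherical function $\omega^\lambda(s,s')$ is the average of the character of $U_\lambda$ over all $g\in G$ with $gs=s'$. It depends only on the type of $(s,s')$, and we write $\omega^\lambda_m$ for its value on $(m^{k/m})$. For $\theta=1$ it is $\chi^\lambda/f^\lambda$, where $f^\lambda=\chi^\lambda(1)$.

Let $\Omega_i$ be $\Omega$ with the $a_i$ cycles of $K$ at corner $i$ removed. It has $2k_i$ tiles, where $k_i=k-m_ia_i$. For $\boldsymbol\lambda=(\lambda^1,\lambda^2,\lambda^3)$ with $\lambda^i\vdash k_i$, put
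$$S_K(\boldsymbol\lambda)=\prod_iF_{\lambda^i}\omega^{\lambda^i}_{m_i}\cdot\mathbb E\prod_i\omega^{\lambda^i}(s_i|_{\Omega_i},s_{i+1}|_{\Omega_i}).$$
In this expectation the $s_i$ are independent uniform extensions of the partial matchings of $K$.

**2.1 Theorem.** *We have*
$$N(n;K)=\prod_i\frac{v_{m_i}(k_i)\,M_{k-b_i}}{M_{k_i}}\ \sum_{\boldsymbol\lambda}S_K(\boldsymbol\lambda).$$

**Proof.** On matchings of $\Omega_i$, the indicator of having type $(m_i^{k_i/m_i})$ is an invariant matrix. Its eigenvalue on $U_\lambda$ is $v_{m_i}(k_i)\omega^\lambda_{m_i}$, so it equals $v_{m_i}(k_i)\sum_\lambda\omega_{m_i}^\lambda E_\lambda$. Multiply the three indicators and sum over the $\prod M_{k-b_i}$ triples of extensions. $\Box$

To truncate this sum we need two estimates. Define the *depth* of $\nu\vdash k$ to be $k-\max(\nu_1,\nu_1')$. For $t>0$ and $0\le D\le k^{1/3}$,
$$\sum_{\operatorname{depth}\nu\ge D}(f^\nu)^{-t}\le C_t\,k^{-tD/2}. \tag{4}$$
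Indeed, let $k$ be large. There are at most $2p(b)=e^{O(\sqrt b)}$ partitions of depth $b$, where $p$ is the partition function. For $\max(1,D)\le b\le k/4$ they satisfy
$$f^\nu\ge\binom{k-b}{b}\ge(3/e)^b(ek/4b)^b\ge(3/e)^bk^{D/2},$$
since $(ek/4b)^b$ increases in this range. For $b>k/4$ we have $f^\nu\ge c^k$ with an absolute constant $c>1$ [11, §2]. Summing gives (4).

The second estimate starts from the bound of Fomin and Lulov [8]. If $\nu\vdash k=am$, then
$$|\chi^\nu(m^a)|\le\frac{a!\,m^a}{(k!)^{1/m}}(f^\nu)^{1/m}\le e\sqrt k\,(f^\nu)^{1/m}. \tag{5}$$
Its proof uses rim hook tableaux. We transfer it to $\theta=2$ without a rim hook rule.

**2.2 Theorem.** *For each $\epsilon>0$ there is a constant $B$ such that, for all $\lambda\vdash k$ and all divisors $m\ge2$ of $k$,*
$$|\omega^\lambda_m|\le(2k)^B\,F_\lambda^{-\frac12\left(1-\frac1m\right)+\epsilon}.$$

**Proof.** For $\theta=1$ this is (5). Let $\theta=2$ and $\epsilon<1/2$. Fix a matching $s$, choose one tile from each of its pairs, and let $\mathfrak S_k$ permute the chosen tiles. The type of $(s,ws)$ is the cycle type of $w$. Hence $\omega^\lambda$ is a positive definite class function on $\mathfrak S_k$, and
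$$\omega^\lambda=\sum_\nu\alpha_\nu\chi^\nu,\qquad \alpha_\nu\ge0,\qquad\sum_\nu\alpha_\nu f^\nu=1.$$
Put $\sigma=\sum\alpha_\nu^2=\sum_\rho z_\rho^{-1}\omega^\lambda(\rho)^2$. Since $E_\lambda^2=E_\lambda$,
$$\sum_\rho z_\rho^{-1}2^{-\ell(\rho)}\omega^\lambda(\rho)^2=\frac{M_k}{2^kk!\,F_\lambda}\le\frac1{F_\lambda}.$$
Take an integer $t\ge2^{1/\epsilon}$. We have $\sum_\rho z_\rho^{-1}t^{\ell(\rho)}=\binom{k+t-1}{k}\le(2k)^t$ and $|\omega^\lambda|\le1$. Hölder's inequality therefore gives
$$\sigma\le(2k)^tF_\lambda^{-(1-\epsilon)}.$$

Now $\alpha_\nu\le\min(1/f^\nu,\sqrt\sigma)$, so
$$\alpha_\nu\le(f^\nu)^{-1/m-\epsilon}\,\sigma^{(1-1/m-\epsilon)/2}.$$
By (5),
$$|\omega^\lambda_m|\le e\sqrt k\,\sigma^{(1-1/m-\epsilon)/2}\sum_\nu(f^\nu)^{-\epsilon}.$$
The last sum is bounded by (4), and $(1-\epsilon)(1-1/m-\epsilon)\ge1-1/m-2\epsilon$. $\Box$

Let $\iota(K)$ be the number of injections of the tiles of $K$ into $\Omega$, preserving colors if $\theta=1$. Put
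$$Z_n(K)=\frac{\theta\,\iota(K)N(n;K)}{2\prod_iv_{m_i}(k)},\qquad r_K(n)=\iota(K)\prod_i\frac{v_{m_i}(k_i)}{v_{m_i}(k)}\frac{M_{k-b_i}}{M_{k_i}}.$$
The expected number of embeddings of $K$ in a uniformly random gluing is $Z_n(K)/Z_n(\emptyset)$. Directly from the definitions, $r_K(n)\le n^V$, and $r_K(n)\sim(\theta k)^{\chi(K)}$ for fixed $K$.

**2.3 Corollary.** *There are constants $C_1,C_2$ with the following property. If $q\ge1$, $K$ has at most $q$ tiles, and $n\ge C_2q^4$, then*
$$\Big|Z_n(K)-r_K(n)\sum S_K(\boldsymbol\lambda)\Big|\le n^{-5q},$$
*where the sum is over $\lambda^i=(k_i-|\beta^i|,\beta^i)$ with $|\beta^i|\le C_1q$.*

**Proof.** The sum of $\prod_iE_{\lambda^i}(s_i,s_{i+1})$ over all extensions is the trace of a product of three submatrices of orthogonal projections. Its absolute value is thus at most $\min_iF_{\lambda^i}$.

The numbers $\frac12(1-1/m_i)-\mu/6$ are positive with sum 1, so this minimum is at most the corresponding weighted geometric mean. Also $M_{k_i}/M_{k-b_i}\le n^{b_i}$. Theorem 2.2 with $\epsilon=\mu/12$ now gives
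$$|S_K(\boldsymbol\lambda)|\le n^{2q+3B}\prod_iF_{\lambda^i}^{-\mu/12}.$$
Take $D=C_1q$ with $C_1$ large, and then $C_2$ large. Apply (4) to $\lambda^i$ if $\theta=1$, and to $2\lambda^i$ if $\theta=2$. With total error at most $n^{-6q}$, we may keep only the terms in which each $\lambda^i$ has at most $D$ cells outside its first row or, if $\theta=1$, outside its first column. This settles $\theta=2$.

If $\theta=1$, Schur orthogonality and the branching rule show that the average over $s_i$ vanishes unless $\lambda^{i-1}$ and $\lambda^i$ contain a common partition of $k-b_i$. So the three shapes are all nearly rows or all nearly columns. Conjugating all three multiplies $S_K$ by $\prod_i(-1)^{k-k/m_i}=(-1)^{\mu k}=1$. This accounts for the factor $2/\theta$. $\Box$

## 3. Asymptotics of $N(n;K)$.

Call a pattern *convex* if every fan at corner $i$ has at most $m_i$ tiles, so that all boundary angles are at most $\pi$. Call it *strict* if, in addition, every boundary component has an angle less than $\pi$.

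**3.1 Theorem.** *If $K$ is convex, then $Z_n(K)=O(n^{\chi(K)})$. If $K$ is strict, then $Z_n(K)\sim(\theta k)^{\chi(K)}$. In particular,*
$$N(n;\emptyset)\sim\frac2\theta\,v_{m_1}(k)\,v_{m_2}(k)\,v_{m_3}(k). \tag{6}$$

**Proof.** In Corollary 2.3, the term with all $\beta^i$ empty equals 1. It suffices to show that every other fixed term is $O(1)$, and is $o(1)$ if $K$ is strict.

We first rewrite $\omega^\lambda$ for $\lambda=(k-c,\beta)$, with $\beta\vdash c$ fixed. A *list* is a sequence of $2c$ distinct tiles, alternately black and white if $\theta=1$. It is *$s$-paired* if $s$ matches its entries $2j-1$ and $2j$ for all $j$. Let $P$ be the orthogonal projection onto the $U_\lambda$-isotypic part of the space of functions on lists. Set operations on lists will refer to their sets of entries.

(i) *Summing $P(I,J)$ over any one entry of $I$ or $J$ gives zero.* By Pieri's rule, $U_\lambda$ does not occur among functions of only $2c-1$ entries.

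(ii) *We have $P(I,J)=O(n^{-|I\triangle J|/2})$.* Take an entry of $J$ outside $I$. By symmetry, at least $k-4c$ values of that entry give the same $P(I,J)$. Its other values lie in $I$ and decrease $|J\setminus I|$. Use (i) and induction, starting from $|P(I,J)|\le1$.

Let $\Pi(s,s')$ be the sum of $P(I,J)$ over $s$-paired $I$ and $s'$-paired $J$. By Schur's lemma, $\Pi(s,s')=\Pi(s,s)\,\omega^\lambda(s,s')$.

(iii) *We have $\Pi(s,s)\asymp n^c$.* Under $G$ and the permutations of positions, the image of $P$ is $U_\lambda\otimes U_\beta$. So $P(I,I\tau)$ is the character of $U_\beta$ at $\tau$, multiplied by $F_\lambda/\#\{\text{lists}\}\asymp1$. This character has average 1 over the $\tau$ that preserve the pairing of positions. Thus each of the $\asymp n^c$ lists $I$ that are $s$-paired gets a contribution $\asymp1$ from its own rearrangements. By (ii), the lists $J$ with $j\ge1$ new pairs contribute only $O(n^jn^{-2j})$.

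(iv) *If $(s,s')$ has type $(m^{k/m})$, then $\Pi(s,s')=O(n^{c/m})$.* The $s$-edges in $I$ and the $s'$-edges in $J$ form at most $c/m$ cycles and exactly $|I\triangle J|/2$ paths. Each component can be placed in $O(n)$ ways, so (ii) applies.

Use these facts on each $\Omega_i$, with $c_i=|\beta^i|$. Since $F_{\lambda^i}\asymp n^{2c_i}$, we obtain
$$S_K(\boldsymbol\lambda)=O\big(n^{\sum c_i/m_i}\big)\sum_{I_i,J_i}\ \prod_iP_i(I_i,J_i)\,Q_i(J_{i-1},I_i), \tag{7}$$
where $Q_i(J,I)$ is the probability that both lists are $s_i$-paired.

Next we remove terms that cancel. Let $A_i$ be the set of tiles covered by the $i$-edges of $K$. Call an entry of $J_{i-1}$ or $I_i$ *loose* unless an $i$-edge of $K$ joins it to an entry of the same list.

The value of $Q_i(J,I)$ depends only on which entries equal which tiles of $A_i$, and which entries of $J$ equal which entries of $I$. So $Q_i$ is a sum of boundedly many terms, each a constant times a product of indicators of such equations and of their negations. In a nonzero term, the equations force the entries in $A_i$ not to be loose. The $t$ remaining entries require at least $t/4$ new edges, so the constant is $O(n^{-t/4})$.

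Write each negation as 1 minus an indicator and expand. By (i), a product in which some entry does not appear contributes zero to (7). Deleting these products replaces $Q_i$ by a function $Q_i'$ with two properties:

(a) $Q'_i(J,I)=0$ unless $J\setminus A_i=I\setminus A_i$;

(b) $Q'_i(J,I)=O(n^{-l/4})$, where $l$ is the number of loose entries in the two lists.

We can now take absolute values. Give each tile six *flags*, one for each incident corner and side. Say that its flag at corner $i$ on side $i$ is *occupied* if the tile is in $I_i$. Its flag at corner $i$ on side $i+1$ is occupied if the tile is in $J_i$.

Up to renaming tiles outside $K$, there are boundedly many choices of the six lists. Each such class contributes $O(n^\eta)$ to (7), where $\eta$ is the sum of

* $1$ for each tile outside $K$ that is used,
* $1/(4m_i)$ for each occupied flag at a corner $i$,
* $-1/2$ for each corner of a tile with exactly one occupied flag,
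* $-1/4$ for each loose occupied flag.

On a used tile outside $K$, all occupied flags are loose. By (a), they fill one, two or three whole sides. With three sides there are six loose flags. Otherwise there are at least two loose flags and two half-occupied corners. In every case the tile contributes at most
$$1+\sum_i\frac1{2m_i}-\frac32=-\frac\mu2<0.$$

Inside $K$, occupied flags lie in fans, because the cycles were removed from $\Omega_i$. A fan at corner $i$ has a chain of at most $2m_i$ flags, in which neighbors share a corner or face each other across a glued side. Each end of a maximal run of occupied flags costs $1/2$ or $1/4$. A run of length $j$ therefore contributes at most $j/(4m_i)-1/2\le0$. Hence $\eta\le0$.

Suppose $\eta=0$. Then no outside tile is used, and every fan that is used is fully occupied and has angle $\pi$. By (a), occupation passes along each unglued side to the next fan. Since some flag is occupied, an entire boundary component has all its angles equal to $\pi$. This is impossible if $K$ is strict. $\Box$

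For $\theta=1$, equation (6) goes back to Liebeck and Shalev [11]. Magee and Puder [15] proved the analogue of Theorem 3.1 for covers of a closed orientable surface, using skew tableaux and Young's orthogonal form. Using projections to cancel unconstrained indices is an idea from Cassidy's work [5] on free groups.

Arbitrary patterns are handled by a perimeter argument, in the spirit of McCammond and Wise [18].

**3.2 Lemma.** *Let $\Lambda\le W$ be torsion-free. Every connected pattern $K$ in $\Lambda\backslash\mathbb H$ lies in a connected convex pattern whose size is bounded in terms of the size of $K$.*

**Proof.** We may assume that $K$ has an edge. Whenever a fan at corner $i$ has more than $m_i$ tiles, add the whole $2m_i$-cycle containing it. Let $\Phi$ be the number of tiles of degree one plus the total number of edges in fans. The latter number is $2\sum b_i-\sum2m_ia_i$.

A step adds at most $m_i$ edges, completes a cycle, and creates no tile of degree one. So $\Phi$ does not increase.

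If $\Phi$ is unchanged, the step adds a path of exactly $m_i$ edges and completes exactly one cycle. The $m_i-1$ inner tiles of this path are new, since an old one would have had degree one. Such a step preserves $\chi$. The number of other steps is at most the initial value of $\Phi$, and each lowers $\chi$ by at most $\max m_i$. Hence $\chi$ stays bounded below.

There are as many fans as unglued sides. Counting sides and corners gives
$$2\chi=-\mu V+\sum_{\text{fans}}\Big(1-\frac{\text{number of tiles in the fan}}{m_i}\Big)\le-\mu V+\Phi,$$
where we used that a one-tile fan belongs to a tile of degree one. So $V$ stays bounded. Every step adds an edge, and therefore the process stops. $\Box$

Let $\operatorname{fix}(\gamma)$ be the number of tiles fixed by $\gamma\in W$ in a random gluing. It vanishes if $\gamma\notin\Delta$, or if $\gamma\neq1$ has finite order.

**3.3 Corollary.** *If $\gamma\in\Delta$ has infinite order, then $\mathbb E\operatorname{fix}(\gamma)\to(2/\theta)\,c(\gamma)$, where $c(\gamma)$ is the number of cyclic subgroups of $\Delta$ containing $\gamma$.*

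**Proof.** After conjugating, assume that the axis $L$ of $\gamma$ meets $T$. Let $H$ be one of the finitely many cyclic subgroups in question. In $H\backslash\mathbb H$, take the tiles meeting $H\backslash L$ and all edges between them. Enlarge this to a convex pattern $K_H$ by Lemma 3.2.

A local isometry from a compact locally convex surface is injective on fundamental groups [3, II.4.14]. So $\pi_1(K_H)=H$ and $\chi(K_H)=0$. The only closed geodesic of $H\backslash\mathbb H$ lies in the interior of $K_H$, so $K_H$ is strict. For each of its $2/\theta$ colorings, the expected number of embeddings tends to 1.

Let $x$ be a tile fixed by $\gamma$, with stabilizer $\Lambda$. The stabilizer $H$ of $L$ in $\Lambda$ is cyclic and contains $\gamma$. The covering $H\backslash\mathbb H\to\Lambda\backslash\mathbb H$ maps $K_H$ into $X$ and sends $T$ to $x$. The tiles $x$ for which this map is injective on tiles correspond bijectively to the embeddings of the various $K_H$. Indeed, an embedding of $K_H$ forces the stabilizer of $L$ in $\Lambda$ to be exactly $H$.

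If the map is not injective on tiles, the closed walks in its image generate a subgroup of $\Lambda$ strictly larger than $H$. This subgroup moves $L$, so it is nonelementary. By Lemma 3.2, $x$ then lies in one of finitely many connected convex patterns whose fundamental groups are not virtually abelian. These have $\chi\le-1$, so the expected number of such $x$ is $O(1/n)$. $\Box$

## 4. The spectral gap.

Let $\pi$ be the representation of $W$ on the functions on $\Omega$ that have sum zero on each $G$-orbit. Its trace at $\gamma$ is $\operatorname{fix}(\gamma)-2/\theta$ if $\gamma\in\Delta$, and zero otherwise. For $x\in\mathbb C[W]$, let $\|x\|_{\rm reg}$ be its operator norm on $\ell^2(W)$, and let $\tau(x)$ be its coefficient at the identity.

**4.1 Theorem.** *Let $\epsilon>0$, and choose a gluing uniformly at random.*

(a) *For self-adjoint $x\in\mathbb C[W]$, we have $\|\pi(x)\|\le\|x\|_{\rm reg}+\epsilon$ with probability $1-O(1/n)$.*

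(b) *With probability tending to 1, $X$ is connected and $|\operatorname{gap}(X)-1/4|<\epsilon$.*

The proof uses the polynomial method of Chen, Garza-Vargas, Tropp and van Handel [6]. It was adapted to surface groups in [16], and to free products of finite groups by Barbieri and Jezernik [1]. We verify its two inputs first. Write $(n)_L=n(n-1)\cdots(n-L+1)$.

**4.2 Lemma.** *Let $\gamma$ have word length at most $q$, where $q\ge1$. For $n\ge Cq^4$, the quantity $Z_n(\emptyset)\,\mathbb E\operatorname{tr}\pi(\gamma)$ is within $n^{-3q}$ of a rational function of $n$. Its denominator can be taken to be a fixed power of $(n)_L$, where $L=O(q)$ depends only on $q$.*

**Proof.** Classify the fixed points of $\gamma$ by the closed walk that a word for $\gamma$ traces out. This writes $Z_n(\emptyset)\,\mathbb E\operatorname{fix}(\gamma)$ as a sum of at most $2q^q$ terms $Z_n(K)$, each $K$ having at most $q$ tiles. By Corollary 2.3, it remains to see that the retained terms are rational with denominators of the stated form. This is clear for $r_K(n)$.

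Let $\lambda=(k-c,\beta)$. By the theory of character polynomials [14, I.7], the character of $U_\lambda$ at $g$ is a linear combination of counts, with coefficients independent of $k$. Each count is the number of sequences of at most $2c$ distinct tiles, of prescribed colors, that $g$ rearranges in a prescribed way. In particular $F_\lambda$ is a polynomial in $k$.

Given $gs=s'$, the probability of a prescribed rearrangement is zero or $\theta^{-j}/(k)_j$ with $j\le2c$. It depends only on the edges of $s$ and $s'$ inside the sequence. In a union of $2m$-cycles, the number of sequences with prescribed internal edges is a polynomial in $k$. This handles $\omega^\lambda_m$.

For the expectation in $S_K$, group the sequences by their coincidences with one another and with tiles of $K$. The size of each class is a polynomial in $k$. By inclusion-exclusion, the probability of prescribed internal $s_i$-edges is an integer combination of the ratios $M_{k-b_i-j}/M_{k-b_i}$ with $j=O(q)$. Each term thus has boundedly many denominators, all dividing $(n)_L$. $\Box$

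Define
$$u(\gamma)=\lim_n\big(Z_n(\emptyset)\,\mathbb E\operatorname{tr}\pi(\gamma)-n\tau(\gamma)\big),$$
and extend $u$ linearly. The limit exists by Corollary 3.3, or by Lemma 4.2 and (6) when $\gamma=1$.

The function $u$ is supported on the set $\mathcal P$ of proper powers and elements of finite order. Translation lengths of infinite-order elements of $W$ are bounded below, so $|u(\gamma)|$ grows at most linearly in the word length.

**4.3 Lemma.** *For $x\in\mathbb C[W]$ we have $\limsup_p|u(x^p)|^{1/p}\le\|x\|_{\rm reg}$.*

**Proof.** We adapt the argument of [16], with the positivity device of Magee and de la Salle [17]. Let $y_1,\dots,y_p$, with $p\ge2$, come from a fixed finite set of elements with nonnegative coefficients. We claim that
$$\sum_{\gamma\in\mathcal P}(y_1\cdots y_p)(\gamma)\le p^C\prod_j\|y_j\|_{\rm reg}. \tag{8}$$

Fix $o\in\mathbb H$. Given $\gamma\in\mathcal P$, choose $b\in W$ with $bo$ at bounded distance from the point nearest $o$ on the axis or fixed set of $\gamma$. We write $\gamma=b\,a\,a\,c\,b^{-1}$ as follows. If $\gamma=\delta^j$ has infinite order and $j\ge2$, take $a=b^{-1}\delta b$ and $c=a^{j-2}$. If $\gamma$ has finite order, take $a=1$, so that $c$ lies in a fixed finite set. For each $a$, only $O(p)$ values of $c$ occur in (8).

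Nonzero translation lengths and rotation angles are bounded below. Hence $bo$, $bao$, $ba^2o$, $ba^2co$ lie at bounded distance from four points occurring in order on the segment $[o,\gamma o]$.

A path of length $O(p)$ passes within $O(\log p)$ of every point of the segment joining its ends [3, III.H.1.6]. Apply this four times. Any word contributing to $\gamma$ splits into five consecutive subwords with values in
$$\mathcal Bb\mathcal B,\quad \mathcal Ba\mathcal B,\quad \mathcal Ba\mathcal B,\quad \mathcal Bc\mathcal B,\quad \mathcal Bb^{-1}\mathcal B.$$
Here $\mathcal B$ is the set of elements moving $o$ by at most $C\log p$, and $|\mathcal B|=p^{O(1)}$.

Fix the four cut positions. Let $z_1,\dots,z_5$ be the five subproducts of $y_1\cdots y_p$, each multiplied on both sides by the sum of the elements of $\mathcal B$. By Cauchy–Schwarz,
$$\sum_{a,b,c}z_1(b)z_2(a)z_3(a)z_4(c)z_5(b^{-1})\le Cp\prod_i\|z_i\|_2\le Cp\,|\mathcal B|^{10}\prod_j\|y_j\|_{\rm reg}.$$
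Summing over the cut positions proves (8).

Hyperbolic groups have the rapid decay property [9]: if $y$ is supported on words of length at most $l$, then $\|y\|_{\rm reg}\le C(1+l)^C\|y\|_2$. So the coefficientwise absolute value of $x^l$ has norm at most $Cl^C\|x\|_{\rm reg}^l$. Cut $x^p$ into blocks $x^l$ and one shorter block, and apply (8). The upper limit in the lemma is at most $(Cl^C)^{1/l}\|x\|_{\rm reg}$. Now let $l\to\infty$. $\Box$

**Proof of Theorem 4.1.** (a) Constants may now depend on $x\ne0$. Let $\phi$ be a polynomial of degree at most $q$, where $q\ge1$, and let $\|\phi\|$ be its maximum modulus on $[-\|x\|_1,\|x\|_1]$. Put
$$\Psi_n(\phi)=n^{-1}Z_n(\emptyset)\,\mathbb E\operatorname{tr}\phi(\pi(x)).$$
Then $|\Psi_n(\phi)|\le C\|\phi\|$ and $\|\phi(x)\|_1\le C^q\|\phi\|$. By Lemma 4.2, for $n\ge n_0=C_3q^4$,
$$|\Psi_n(\phi)-R(1/n)|\le\|\phi\|/n^2.$$
Here $R=R_1/R_2$, and $R_2(t)$ is a fixed power of $\prod_{j<L}(1-jt)$. Since $R(1/n)$ is bounded, $R_1$ is a polynomial of degree $O(q)$.

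For $C_3$ large, $1/2\le R_2\le1$ on $[0,1/n_0]$. Every point of this interval is within $C/n_0^2$ of some $1/n$ with $n\ge n_0$ admissible, and there $|R_1|\le C\|\phi\|$. Markov's inequality on the interval gives $\max|R_1'|\le Cq^2n_0\max|R_1|$. For $C_3$ large it follows that $\max|R_1|\le C\|\phi\|$.

Markov's inequality then gives $|R'|\le Cq^6\|\phi\|$ and $|R''|\le Cq^{12}\|\phi\|$. Since $R(0)=\tau(\phi(x))$ and $R'(0)=u(\phi(x))$, we get
$$|u(\phi(x))|\le Cq^6\|\phi\|,\qquad\Big|\Psi_n(\phi)-\tau(\phi(x))-\frac{u(\phi(x))}n\Big|\le\frac{Cq^{12}\|\phi\|}{n^2}. \tag{9}$$
For $n<n_0$ the second inequality follows from the first and the bound on $\Psi_n$.

The Chebyshev coefficients of a smooth function decay faster than any power. So $\phi\mapsto u(\phi(x))$ extends to a compactly supported distribution, and the expansion in (9) holds for smooth $\phi$ with error $O_\phi(n^{-2})$.

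A compactly supported distribution whose $p$th moments have $p$th roots with upper limit at most $r$ in modulus is supported in $[-r,r]$ [6, §4]. By Lemma 4.3 we may take $r=\|x\|_{\rm reg}$. Choose a smooth $\phi\ge0$ that vanishes near $[-r,r]$ and equals 1 outside $[-r-\epsilon,r+\epsilon]$. Then $\mathbb E\operatorname{tr}\phi(\pi(x))=O(1/n)$, which proves (a).

(b) This deduction is due to Hide and Magee; see [10] and the appendix of [12]. By (a), every subsequence has a further subsequence along which, almost surely, the representations $\pi$ induce a $*$-homomorphism from the reduced $C^*$-algebra of $W$ to bounded matrix sequences modulo null sequences. A $*$-homomorphism is contractive on matrices of every size. By finite-rank approximation,
$$\Big\|\sum a_\gamma\otimes\pi(\gamma)\Big\|\le\Big\|\sum a_\gamma\otimes\gamma\Big\|_{\rm reg}+o(1) \tag{10}$$
in probability, for any finite family of compact operators $a_\gamma$ on $L^2(T)$.

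Integration over unit balls in $\mathbb H$ multiplies a Laplace eigenfunction of eigenvalue $t$ by a number $\kappa(t)$. The function $\kappa$ is strictly decreasing on $[0,1/4]$, and the operator has norm $\kappa(1/4)$ on $L^2(\mathbb H)$. On $L^2(X)=L^2(T)\otimes\mathbb C^\Omega$ it is a finite sum $\sum a_\gamma\otimes\gamma$ with Hilbert–Schmidt coefficients. By (10), with probability tending to 1, the summand belonging to $\pi$ has no eigenvalue in $[0,1/4-\epsilon]$.

The rest of $L^2(X)$ carries the Neumann spectrum of $T$ and, if $\theta=1$, its Dirichlet spectrum. Apart from the simple Neumann eigenvalue 0, these lie in $[1/4,\infty)$ for every hyperbolic triangle [4, Ch. 8]. So $X$ is connected and $\operatorname{gap}(X)>1/4-\epsilon$. Finally, the diameter of $X$ tends to infinity, and Cheng's comparison theorem [7] gives $\operatorname{gap}(X)\le1/4+o(1)$. $\Box$

## 5. Arithmetic surfaces.

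From now on $(m_1,m_2,m_3)=(2,3,7)$, so that $W$ is arithmetic [20].

**5.1 Theorem.** *Formulas (2) and (3) hold. Moreover, fix $\epsilon,R>0$. In either family, the proportion of surfaces $X$ with all the following properties tends to 1.*

(a) *$X$ covers the orbifold $W\backslash\mathbb H$.*

(b) *$|\operatorname{gap}(X)-1/4|<\epsilon$.*

(c) *The injectivity radius exceeds $R$ outside a set of area $\epsilon\operatorname{area}(X)$.*

Let $\mathbf G$ be $\operatorname{Isom}(\mathbb H)$ if $\theta=2$, and $\operatorname{Isom}^+(\mathbb H)$ if $\theta=1$. In the second case put $h=2g-2$. We are counting $\mathbf G$-conjugacy classes of torsion-free cocompact arithmetic lattices of covolume $2\pi h$.

By the classification of signatures [13], $\Delta$ has covolume $2\pi/(42\theta)$, and every cocompact lattice of $\mathbf G$ not conjugate to it has covolume at least $2\pi/(24\theta)$. Put
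$$k=42h,\qquad d=\theta k,$$
and let $\mathcal S$ be the set of torsion-free subgroups of index $d$ in $\Delta$.

**5.2 Lemma.** *A cocompact lattice $\Gamma\le\operatorname{Isom}(\mathbb H)$ of covolume $2\pi\xi$ has at most $j\,p(j)\,(j^Cj!)^\xi$ torsion-free subgroups of index $j$, where $C$ is absolute.*

**Proof.** Let the quotient orbifold have underlying surface $\Sigma$ with $t$ boundary circles and $r$ corners. Then
$$\xi=-\chi(\Sigma)+\sum_{\text{cone points}}\Big(1-\frac1m\Big)+\frac12\sum_{\text{corners}}\Big(1-\frac1m\Big),$$
where the angle is $2\pi/m$ at a cone point and $\pi/m$ at a corner.

We use the standard presentation of $\Gamma$ [13] to count actions on $j$ points with torsion-free stabilizers. Each cone point requires a permutation of type $(m^{j/m})$. Each boundary circle requires a permutation $w$ and a chain of perfect matchings from some $s$ to $ws$. The chain has one step for each corner on the circle, of type $(m^{j/2m})$. For given $w$ the number of chains is a trace on the matching module, namely
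$$\sum_{\lambda\vdash j/2}\chi^{2\lambda}(w)\prod v_m(j/2)\,\omega_m^\lambda,$$
where $\theta=2$ and the product is over the corners on that circle.

The one remaining relation involves a product of commutators or squares. The Frobenius–Schur formula counts its solutions, weighted by class functions $\varphi$ at the cone points and circles, as
$$j!\sum_{\nu\vdash j}\Big(\frac{f^\nu}{j!}\Big)^{\chi(\Sigma)+t}\prod_\varphi\frac{\sum_w\varphi(w)\chi^\nu(w)}{f^\nu}.$$
By (5), a cone point contributes at most $(j!/f^\nu)^{1-1/m}$ in absolute value. A circle contributes zero unless $\nu=2\lambda$. In that case it contributes $j!/f^\nu$ times one factor for each corner. By Theorem 2.2 and Stirling's formula, such a factor satisfies
$$|v_m(j/2)\,\omega^\lambda_m|\le j^C\,(j!/f^\nu)^{\frac12(1-1/m)}(f^\nu)^{1/340}.$$
Since $\xi\ge1/84$, we have $r\le4(\xi+1)\le340\xi$. So each $\nu$ contributes at most $j!\,(j^Cj!)^\xi$. Each subgroup accounts for $(j-1)!$ actions. $\Box$

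As $(j^Cj!)^{1/j}\sim j/e$, the lemma has the following consequence. Uniformly over cocompact lattices of $\mathbf G$ not conjugate to $\Delta$, the number of torsion-free subgroups of covolume $2\pi h$ is at most
$$\Big(\big(\tfrac47+o(1)\big)\frac de\Big)^h. \tag{11}$$

Call $\Lambda\in\mathcal S$ *exceptional* if it is not its own normalizer in $\Delta$, or if $\Lambda\subset y\Delta y^{-1}$ for some $y\in\mathbf G\setminus\Delta$.

**5.3 Lemma.** *The number of exceptional subgroups is also bounded by (11).*

**Proof.** We first show that $W$ has at most $C^jj^{j/84}$ subgroups of index $j$, torsion allowed. Such a subgroup gives a surface made of $j$ tiles, possibly with boundary, of Euler characteristic at least $-j/84$.

Glue the tiles into a polygon along a spanning tree, and mark the sides that lie on the boundary of the surface. There are at most $C^j$ outcomes. After the marked sides are shrunk to points, the pairing of the other sides is a rooted one-face map on a closed surface of Euler characteristic at least $-j/84$. This map is a plane tree with at most $2+j/84$ extra edges, possibly twisted. The tree with its extra half-edges has at most $C^j$ possibilities, and their pairing and twists at most $(6j)^{2+j/84}$. This proves the bound.

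If $\Lambda$ is not its own normalizer, it is normal of prime index $l$ in a subgroup of index $j=84h/l$ in $W$. That subgroup has at most $3j$ generators, hence at most $l^{3j}\le C^h$ normal subgroups of index $l$. So there are at most $C^hh^{h/2}$ such $\Lambda$.

Now suppose that $\Lambda\subset y\Delta y^{-1}$ with $y\notin\Delta$. Having least covolume, $\Delta$ is its own normalizer in $\mathbf G$. So $\Delta\cap y\Delta y^{-1}$ is a proper finite-index subgroup of $\Delta$, and (11) applies to it. It remains to show that only $h^{O(1)}$ cosets $y\Delta$ can occur.

Fix a free subgroup of rank four in $\Delta$, written as a free product of two groups of rank two. By the pigeonhole principle, each factor contains a nonidentity element of $\Lambda$ of word length $O(\log h)$. Call these elements $\alpha$ and $\beta$.

Choose $y$ within its coset so that it moves a base point $o$ a bounded distance. Then $\alpha$, $\beta$, $y^{-1}\alpha y$ and $y^{-1}\beta y$ all lie in $\Delta$ and move $o$ by $O(\log h)$. There are $h^{O(1)}$ such quadruples. Each determines $y$, because the nonelementary group $\langle\alpha,\beta\rangle$ has trivial centralizer. $\Box$

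**Proof of Theorem 5.1.** Mark a tile of $\Omega$, black if $\theta=1$. Each member of $\mathcal S$ is the stabilizer of this tile in exactly $|G|/d$ connected gluings. Almost all gluings are connected by Theorem 4.1. Stirling's formula gives $v_m(k)\sim\sqrt m\,(d/e)^{k-k/m}$, so by (6),
$$\frac{|\mathcal S|}{d}\sim\frac{N(n;\emptyset)}{|G|}\sim\frac{2\sqrt{42}}{\theta\,|G|}\Big(\frac de\Big)^{2k+h}.$$
With $|G|=(2k)!$ this is asymptotic to the right side of (3). With $|G|=(k!)^2$ it is asymptotic to
$$\frac1{\pi\sqrt{42}\,h}\Big(\frac{42h}e\Big)^h,$$
and hence to the right side of (2). In both cases (11) is exponentially smaller.

By [2, Thm. 1.6], $\operatorname{Isom}(\mathbb H)=PGL_2(\mathbb R)$ has at most $h^{O(\log h)}$ conjugacy classes of maximal cocompact arithmetic lattices of covolume at most $2\pi h$. Every lattice we are counting lies in the intersection of one of these with $\mathbf G$, and each class gives at most two $\mathbf G$-classes. By (11), the lattices not conjugate into $\Delta$ are negligible. By Lemma 5.3, so are the exceptional members of $\mathcal S$.

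A nonexceptional member of $\mathcal S$ has exactly $d$ conjugates under $\mathbf G$ that lie in $\Delta$. This proves (2), (3) and (a). It also shows that the uniform distribution on arithmetic surfaces is within $o(1)$, in total variation, of the distribution of the surface of a random gluing. Part (b) therefore follows from Theorem 4.1.

Finally, a tile containing a point of injectivity radius at most $R$ is fixed by one of finitely many nonidentity elements of $W$. By Corollary 3.3 the expected number of such tiles is bounded, which gives (c). $\Box$

Note that the limit in (b) does not decide whether a typical gap lies above or below $1/4$, and it gives no information about the congruence surfaces.
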